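\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\PO}{\mathrm{PO}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cs}{\operatorname{cs}}
\newcommand{\wz}{\operatorname{wz}}
\newcommand{\wt}{\widetilde}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theointro}{Theorem}
\renewcommand{\thetheointro}{\Alph{theointro}}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
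\theoremstyle{remark}
\newtheorem{remarkintro}{Remark}

\title[Lattices with many strictly GHC-regular components]{Hyperbolic lattices with exponentially many components of anti-de Sitter \\ strictly GHC-regular representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $d\geq 4$, we construct $\mathrm{AdS}^{d,1}$ strictly GHC-regular representations of uniform lattices of $\PO_{d,1}(\R)$ which do not deform to Fuchsian ones, even after restriction to a subgroup of finite index. This answers a question of Barbot in all these dimensions. In fact, every closed arithmetic hyperbolic $d$-manifold of simplest type has a sequence of finite covers along which the number of components of such representations grows exponentially with the volume, the largest possible rate. The same lower bound holds for flat conformal structures and for quasi-Fuchsian representations into $\PO_{d+1,1}(\R)$.

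The representations are obtained by bending along totally geodesic complexes with strata of codimension three. They are distinguished by a Chern--Simons class, which is Poincar\'e dual to a weighted sum of these strata.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The \emph{anti-de Sitter space} $\mathrm{AdS}^{d,1}$ is the set of negative lines in $\R^{d,2}$, and its isometry group is $\PO_{d,2}(\R)$. A discrete and faithful representation $\rho:\G\to\PO_{d,2}(\R)$ is called \emph{strictly GHC-regular}, or \emph{AdS quasi-Fuchsian}, when $\rho(\G)$ acts cocompactly on the convex hull of an invariant acausal topological $(d-1)$-sphere in $\partial\mathrm{AdS}^{d,1}$. For torsion-free groups, these representations are holonomies of globally hyperbolic, spatially compact anti-de Sitter spacetimes \cite{Mess,Bar08,BM}.

The basic examples are the \emph{Fuchsian} representations, given by uniform lattices in the stabilizer of a totally geodesic copy of $\HH^d$. Barbot \cite{Bar15}, building on his work with M\'erigot \cite{BM}, proved that the set $\chi^{\mathrm s}(\G,\PO_{d,2}(\R))$ of strictly GHC-regular characters is a union of connected components of the character variety $\chi(\G,\PO_{d,2}(\R))$. So all deformations of a Fuchsian representation, however large, are strictly GHC-regular. For surface groups the converse holds by the work of Mess \cite{Mess}, and Barbot asked whether it holds in general.

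\begin{question}[Introduction of \cite{Bar15}; see also \cite{LM} and Section 5 of \cite{survey}]
Let $\G$ be a uniform lattice of $\PO_{d,1}(\R)$. Can every strictly GHC-regular representation of $\G$ be deformed to a Fuchsian one?
\end{question}

Lee and Marquis \cite{LM} found Gromov-hyperbolic Coxeter groups for which $\chi^{\mathrm s}$ is disconnected, with $d=4$ and $d=6$. Their groups are not lattices, and they left the Question open. Monclair, Schlenker and Tholozan \cite{MST} constructed strictly GHC-regular representations for Gromov--Thurston manifolds of all dimensions $d\geq4$, and these groups are not lattices either. We show that the answer is negative for every $d\geq 4$, in every commensurability class of uniform arithmetic lattices of simplest type.

\begin{theointro}\label{thm:A}
Let $d\geq4$. Every uniform arithmetic lattice of simplest type in $\PO_{d,1}(\R)$ has a torsion-free subgroup $\G_1$ of finite index, and a surjection $\G_1\to\Z$, such that the preimages $\G_n$ of $n\Z$ satisfy the following for all $n\geq1$:
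\begin{itemize}
\item the group $\G_n$ has $2^n$ strictly GHC-regular representations, one of them Fuchsian, whose restrictions to any subgroup $\G'$ of finite index lie in $2^n$ distinct components of $\chi(\G',\PO_{d,2}(\R))$;
\item the number of components of $\chi^{\mathrm s}(\G_n,\PO_{d,2}(\R))$ lies between $2^n$ and $C^n$, where $C$ does not depend on $n$.
\end{itemize}
\end{theointro}

Lee and Marquis also obtained, again for groups which are not lattices, disconnected spaces $\chi^{\mathrm q}(\G,\PO_{d+1,1}(\R))$ of \emph{quasi-Fuchsian} characters. For a uniform lattice $\G$ of $\PO_{d,1}(\R)$, quasi-Fuchsian means faithful and convex cocompact. Our construction applies to this setting too. Let $\mathcal C(M)$ be the space of flat conformal structures on $M$, modulo diffeomorphisms homotopic to the identity.

\begin{theointro}\label{thm:B}
Let $d\geq4$. Every closed arithmetic hyperbolic $d$-manifold of simplest type has a finite cover $M_1$, with $n$-fold cyclic covers $M_n$, such that both $\mathcal C(M_n)$ and $\chi^{\mathrm q}(\pi_1M_n,\PO_{d+1,1}(\R))$ have at least $2^n$ connected components.
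\end{theointro}

In dimension $3$, Apanasov \cite{Apa} found non-standard conformal structures on closed hyperbolic manifolds by means of wild limit spheres. In our examples the quotient of $\HH^{d+1}$ is diffeomorphic to $M_n\times\R$, and it contains an almost totally geodesic copy of $M_n$.

Both theorems follow from a single statement. Let $\eps=\pm1$, and let $V=\R^{d,1}\oplus\R e$ be an orthogonal sum with $\langle e,e\rangle=\eps$. Let $\mathcal Q$ be the component of the quadric $\langle v,v\rangle=-1$ containing $\HH^d$. It is $\HH^{d+1}$ if $\eps=1$, and the double cover of $\mathrm{AdS}^{d,1}$ if $\eps=-1$. Given a closed manifold $M=\G\backslash\HH^d$ and a spacelike immersion $F:\HH^d\to\mathcal Q$, equivariant under a representation $\G\to\SO_0(V)$, we define a Chern--Simons class $\cs(F)\in H^3(M;\R)$. It is invariant under deformation and natural under finite covers.

\begin{theointro}\label{thm:C}
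Let $d\geq4$, $\eps=\pm1$ and $\mu>0$. Every closed arithmetic hyperbolic $d$-manifold of simplest type has a finite cover $M_1$, and a surjection $\pi_1M_1\to\Z$, with the following property. The associated $n$-fold cover $M_n$ carries linearly independent classes $\alpha_1,\dots,\alpha_n\in H^3(M_n;\R)$ such that, for each $J\subset\{1,\dots,n\}$, there are a representation $\rho_J:\pi_1M_n\to\SO_0(V)$ and a $\rho_J$-equivariant spacelike immersion $F_J:\HH^d\to\mathcal Q$ with principal curvatures in $(-\mu,\mu)$ and
$$\cs(F_J)=\sum_{j\in J}\alpha_j .$$
The representation $\rho_\varnothing$ is the Fuchsian one.
\end{theointro}

The proof goes as follows. Section \ref{sec:cs} introduces the invariant. Section \ref{sec:origami} is about piecewise linear isometric maps from $\R^3$ to $\R^{3,1}$ or $\R^4$. Each vertex of such a map has a Wess--Zumino number. We construct finitely many vertices whose edges can be matched in pairs and whose numbers have non-zero sum; this sum is a period of the Cartan $3$-form on $\SO(3)$. In Section \ref{sec:complex} we realize these vertices as the codimension three strata of a totally geodesic complex in an arithmetic manifold. In Section \ref{sec:bend} we bend along the complex and compute the invariant.

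\begin{remarkintro}
For $d=2m$, strictly GHC-regular subgroups act properly and cocompactly on $\mathrm O(2m,2)/\mathrm U(m,1)$ (see \cite{GGKW,MST}). So for every $m\geq2$, Theorem \ref{thm:A} gives compact quotients of this space by groups isomorphic to lattices of $\SO(2m,1)$ which cannot be deformed, even virtually, to the standard quotients by those lattices.
\end{remarkintro}

\begin{remarkintro}
The hypothesis $d\geq4$ is used only for the linear independence of the $\alpha_j$. For $d=3$ these classes are equal and non-zero, and the proof gives $n+1$ components in place of $2^n$.
\end{remarkintro}

\begin{remarkintro}
Several ingredients have a history. For bending along disjoint hypersurfaces, see Johnson--Millson \cite{JM}. Bending along branched hypersurfaces has been studied as a source of local or infinitesimal deformations, for instance in \cite{KM,BS,Mon}, and the spacetimes of \cite{MST} are built from hypersurfaces pleated around a stratum of codimension two. The class $\cs$ is a relative, real-valued form of the invariant of Chern and Simons \cite{CS}. The folding in Section \ref{sec:family} is a variant of Zalgaller's \cite{Zal}, and the rescaling in Lemma \ref{lem:flatten} is in the spirit of Pogorelov's averaging of isometric surfaces. Lemma \ref{lem:embed} is a combination argument of a familiar kind, cf.\ \cite{BC}.
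\end{remarkintro}

\section{A Chern--Simons class}\label{sec:cs}

In this section $d\geq3$, and $\G\subset\SO_0(d,1)\subset\SO_0(V)$ is a torsion-free uniform lattice. We write $\rho_0$ for its inclusion and set $M=\G\backslash\HH^d$. On any general linear group, $\Theta$ denotes the closed bi-invariant $3$-form $\tr\big((g^{-1}dg)^3\big)$.

A \emph{framing} of a representation $\rho:\G\to\SO_0(V)$ is a smooth map $\Phi:\HH^d\to\GL(V)$ such that
\begin{equation}\label{eq:equiv}
\Phi(\g z)=\rho(\g)\Phi(z)\g^{-1}\qquad(\g\in\G).
\end{equation}
The form $\Phi^*\Theta$ descends to $M$, and we write $[\Phi]\in H^3(M;\R)$ for its class.

Let $F:\HH^d\to\mathcal Q$ be a $\rho$-equivariant spacelike immersion with unit normal $\nu$. Using $V=T_z\HH^d\oplus\R z\oplus\R e$, define
$$\Phi_F(z)(\xi+sz+te)=d_zF(\xi)+sF(z)+t\nu(z),\qquad \cs(F)=[\Phi_F].$$
By bi-invariance of $\Theta$, this class does not depend on the sign of $\nu$, and it is unchanged when $F$ is composed with an element of $\mathrm O(V)$. It vanishes for the inclusion $\HH^d\subset\mathcal Q$, and it pulls back under finite covers.

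\begin{lemma}\label{lem:cs}
\begin{enumerate}
\item If $\Phi_t$ is a smooth family of framings of representations $\rho_t$, then $[\Phi_t]$ is constant.
\item If $\phi$ is a diffeomorphism of $\HH^d$ commuting with $\G$, then $\cs(F\circ\phi)=\cs(F)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The form $b=\Phi_t^{-1}d\Phi_t$ satisfies $\g^*b=\g b\g^{-1}$ and $db=-b\wedge b$. Hence $\frac{d}{dt}\tr(b^3)=-3\,d\tr(\dot b\wedge b)$, and $\tr(\dot b\wedge b)$ descends to $M$.

(2) We have $\Phi_{F\circ\phi}=(\Phi_F\circ\phi)D$, where $D=\Phi_\phi$ is a framing of $\rho_0$. For any framing $\Phi$,
$$(\Phi D)^*\Theta=\Phi^*\Theta+D^*\Theta-3\,d\tr(\Phi^{-1}d\Phi\wedge dD\,D^{-1}),$$
and the last trace descends to $M$. Since $\phi$ induces a diffeomorphism of $M$ homotopic to the identity, it remains to show that $[D]=0$.

View $D$ as an automorphism of the flat bundle with holonomy $\rho_0$, which is isomorphic to $TM\oplus\R^2$. Clutching by $D$ gives a bundle $E$ over $M\times\mathbb S^1$. The Chern--Weil formula for the connection $d+tD^{-1}dD$ shows that $p_1(E)$ is a non-zero multiple of $[D]\times[dt]$ in real cohomology. The mapping torus $M_\phi$ of $\phi$ is homotopy equivalent to $M\times\mathbb S^1$, and $E$ corresponds to $TM_\phi\oplus\R$ under this equivalence. By Mishchenko's theorem \cite{Mis}, higher signatures are homotopy invariants for fundamental groups of closed non-positively curved manifolds. As $M\times\mathbb S^1$ is such a manifold, and is aspherical, the equivalence preserves rational Pontryagin classes. Those of $M\times\mathbb S^1$ vanish because $TM\oplus\R$ is flat. Thus $[D]=0$.
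\end{proof}

Real algebraic sets have finitely many components and are locally connected by piecewise smooth paths. We apply this to representation varieties without further comment.

\begin{proposition}\label{prop:ads}
Let $\eps=-1$, and let $F,F'$ be spacelike immersions equivariant under $\rho,\rho':\G\to\SO_0(d,2)$. Then $\rho$ and $\rho'$ are strictly GHC-regular. If they lie in the same component of $\chi(\G,\PO_{d,2}(\R))$, then $\cs(F)=\cs(F')$.
\end{proposition}

\begin{proof}
We use the following standard facts (see \cite{Mess,Bar08} and Section 3 of \cite{MST}). Let $S$ be a closed $d$-manifold. If $\wt S\to\mathcal Q$ is a $\rho$-equivariant spacelike immersion, then it is an embedding, $\rho$ is GHC-regular, and $S$ is a Cauchy hypersurface of a maximal globally hyperbolic spacetime $\rho(\pi_1S)\backslash\Omega_\rho$. Conversely, such a spacetime has a smooth spacelike Cauchy hypersurface. For a Gromov-hyperbolic group, GHC-regular representations are strictly GHC-regular, and they form an open and closed set (Theorems 1.2 and 1.4 of \cite{Bar15}). The domain $\Omega_\rho\subset\mathcal Q$ is then determined by $\rho$ up to sign. In particular the first assertion holds.

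Assume first that $\rho=\rho'$. After changing the sign of $F'$ if necessary, $F$ and $F'$ parametrize Cauchy hypersurfaces of the same spacetime. Slide the first onto the second along a timelike vector field $T$. We get equivariant immersions $F_t$, transverse to $T$, with $F_0=F$ and $F_1=F'\circ\phi$ for a diffeomorphism $\phi$ commuting with $\G$. Using $T$ in place of $\nu$ gives a family of framings. At both ends, $T$ is linearly homotopic to a unit normal through transverse fields. So $\cs(F)=\cs(F')$ by Lemma \ref{lem:cs}.

Next, let $\rho_t$ be a piecewise smooth path in $\mathrm{Hom}(\G,\SO_0(d,2))$ from $\rho$ to $\rho'$. Each $\rho_{t_0}$ has a smooth spacelike Cauchy hypersurface $S_{t_0}$. By trivializing the family of flat bundles, we deform it to a piecewise smooth family of $\rho_t$-equivariant spacelike immersions of $\wt S_{t_0}$, for $t$ near $t_0$. On overlapping intervals, the sliding argument identifies these hypersurfaces compatibly with $\G$, so all of them are identified with $M$. By Lemma \ref{lem:cs}(1) and the first case, the class is constant along the path.

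In general there is a path in $\mathrm{Hom}(\G,\PO_{d,2}(\R))$ from $\rho$ to a conjugate of $\rho'$. It lifts to a path from $\rho$ to an $\mathrm O(V)$-conjugate of $\rho'$ twisted by a character $\G\to\{\pm1\}$. We pass to the kernel of this character, and conclude since finite covers induce injections in real cohomology.
\end{proof}

\begin{proposition}\label{prop:hyp}
Let $\eps=1$, and let $F,F'$ be immersions with principal curvatures in $(-1,1)$, equivariant under $\rho,\rho'$. Then $\rho,\rho'$ are quasi-Fuchsian, and the hyperbolic Gauss maps of $F,F'$ define points of $\mathcal C(M)$. If $\cs(F)\neq\cs(F')$, then the points given by $F$ and by $F'$ lie in distinct components of $\mathcal C(M)$, and $\rho,\rho'$ lie in distinct components of $\chi^{\mathrm q}(\G,\PO_{d+1,1}(\R))$.
\end{proposition}

\begin{proof}
Under this curvature condition, $\rho$ is faithful and convex cocompact, and the Gauss maps $[F\pm\nu]$ are diffeomorphisms onto the two components of the domain of discontinuity. This goes back to Epstein; see Section 4 of \cite{ES}.

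Given a flat conformal structure on $M$, a metric in the conformal class lifts the developing map to an equivariant spacelike immersion $N$ of $\HH^d$ into the light cone of $V$. Let $N^*$ be the isotropic normal field with $\langle N,N^*\rangle=-2$. Define a framing by
$$\xi\mapsto dN(\xi),\qquad z\mapsto\tfrac12(N+N^*),\qquad e\mapsto\tfrac12(N-N^*).$$
Its class does not depend on the metric, by Lemma \ref{lem:cs}(1). It is invariant under diffeomorphisms homotopic to the identity, by the proof of Lemma \ref{lem:cs}(2). By the Ehresmann--Thurston principle, nearby structures are joined, up to isotopy, by piecewise smooth families. So we have a locally constant function $\mathcal C(M)\to H^3(M;\R)$.

For $N=F\pm\nu$ we have $N^*=F\mp\nu$. The maps $dF+t\,d\nu$, $|t|\leq1$, are injective and have the same image. So our function takes the value $\cs(F)$ on both components of the conformal boundary of $\rho$. Finally, the conformal boundary varies continuously along a path of convex cocompact representations (see \cite{Ize,GW}).
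\end{proof}

\section{Origamis and balanced families}\label{sec:origami}

Let $k\subset\R$ be a number field and $U$ a Euclidean space of dimension $3$ defined over $k$. The word \emph{rational} always means defined over $k$. Put $\hat U=U\oplus\R e$, with $\langle e,e\rangle=\eps$, and $H=\SO_0(\hat U)$. Operator norms refer to the Euclidean norm $|x+te|^2=|x|^2+t^2$. Fix $0<\eta<1$.

\subsection{Cones}

An \emph{origami} is a continuous map $f:U\to\hat U$ which is affine on each piece of a locally finite decomposition of $U$ into rational convex polyhedra, the linear part being the restriction of an element of $H$. This element is unique. We identify the origami, up to a translation of $\hat U$, with the resulting piecewise constant function $g:U\to H$, defined almost everywhere. It is \emph{$\eta$-small} if $\|g(x)^{-1}g(y)-1\|\leq\eta$ for all $x,y$. It is a \emph{cone} if $g(tx)=g(x)$ for $t>0$. Two cones are \emph{equivalent} if they differ by left multiplication by an element of $H$.

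The \emph{germ} of an origami $g$ at $u\in U$ is the cone $g_u(x)=\lim_{t\to0^+}g(u+tx)$. The \emph{rank} of a cone is the codimension of the space of translations which preserve it. If $g$ is a cone and $u\neq0$, then $g_u$ is invariant under $\R u$, so it has rank at most $2$.

Choose a coorientation of every plane $P\subset U$. At a generic point of a $2$-face parallel to $P$, the \emph{label} of $g$ is $(g^-)^{-1}g^+$, where $g^\pm$ are the values on the two sides. The label fixes $P$ pointwise. It is therefore inverted by the automorphism $\theta$ of $H$ induced by $e\mapsto-e$. So if $g$ is a cone, then $\check g(x)=\theta(g(-x))$ is a cone whose label at $x\in P$ is the label of $g$ at $-x$.

Fix a smooth radial function $\kappa\geq0$ on $\R^d=U\oplus\R^{d-3}$, of integral $1$ and supported in the unit ball. For an $\eta$-small cone $g$, viewed as a matrix-valued function on $\R^d$, the convolution $\bar g=g*\kappa$ is a smooth map $U\to\GL(\hat U)$. Outside a large ball, $\bar g$ is locally constant along some direction, so $\bar g^*\Theta$ has compact support. Orient $U$ and define the \emph{Wess--Zumino number}
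$$\wz(g)=\int_U\bar g^*\Theta .$$
It depends only on the equivalence class of $g$, is unchanged when $\kappa$ is rescaled, and vanishes if $g$ has rank at most $2$.

A finite family of cones $(g^i)_{i\in I}$ is \emph{balanced} if, for every $u\neq0$ and every equivalence class $c$,
\begin{equation}\label{eq:bal}
\sharp\{i\mid g^i_u\in c\}=\sharp\{i\mid g^i_{-u}\in c\}.
\end{equation}
The aim of this section is the following result.

\begin{theorem}\label{thm:family}
There is a balanced family of $\eta$-small cones with $\sum_i\wz(g^i)\neq0$.
\end{theorem}

\subsection{Two lemmas}

\begin{lemma}\label{lem:periodic}
Let $g$ be an origami with $\|g-1\|<\eta/3$, invariant under a rational lattice of translations. Then the germ $g_0$ belongs to a balanced family of $\eta$-small cones whose Wess--Zumino numbers add up to zero.
\end{lemma}

\begin{proof}
Take an invariant rational triangulation adapted to $g$ and having $0$ as a vertex. All counts below are modulo the lattice. The family consists of the germ $g_x$ for each vertex $x$, and of the cone $\check g_E$ for each edge $E$, where $g_E$ is the germ at an interior point of $E$.

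The convolution of $g$ with a very concentrated rescaling of $\kappa$ maps the quotient torus into a convex set of invertible matrices. So the pull-back of $\Theta$ has integral zero. This integral is $\sum_x\wz(g_x)$, and $\wz(\check g_E)=0$ for all $E$.

We check \eqref{eq:bal} according to the rank of $c$. Suppose that it is $2$. The germ of $g_x$ at $u$ lies in $c$ exactly when an edge $E$ with $g_E\in c$ leaves $x$ in the direction $u$. Passing to the other end of $E$ exchanges $u$ and $-u$. The germ of $\check g_E$ at $u$ has rank $2$ only if $u$ is parallel to $E$, and then it equals the germ at $-u$. So \eqref{eq:bal} holds.

Suppose that $c$ has rank $1$, so it is given by a plane $P$ and a label $\lambda\neq1$. We may assume that $u\in P$. For generic $y\in P$, let $n(y)$ be the number of members of the family with label $\lambda$ along $P$ at $y$. A triangle parallel to $P$ with label $\lambda$ contributes to $n(y)$ the number of its corners at which $y$ points inwards, plus the number of its edges at which $y$ points outwards. This is $0+2$ or $1+1$. Hence $n$ is constant. The sum of the two one-sided limits of $n$ at $u$ is
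$$\sum_{c'}m(c')\,\sharp\{i\mid g^i_u\in c'\},$$
where $m(c')$ counts the half-planes of $P\smallsetminus\R u$ on which $c'$ has label $\lambda$. Compare this with the same sum at $-u$. The terms of rank $2$ agree, and the only other class with $m(c')\neq0$ is $c$. So \eqref{eq:bal} holds for $c$.

The single class of rank $0$ is then balanced by counting all members.
\end{proof}

Equip $\VV=U\oplus\hat U$ with the quadratic form $\eps(|x|^2-\langle y,y\rangle)$, and let $\beta$ be its polarization. It has signature $(3,4)$, and it has Witt index $3$ over $k$ since the diagonal $\{(x,x)\}$ is totally isotropic. The graph of an origami is made of totally isotropic pieces. So is the graph of a piecewise linear isometric map $\R^3\to\R^4$, for the form $|a|^2-|b|^2$ on $\R^3\oplus\R^4$. The next lemma turns maps of the second kind, however sharply folded, into almost flat maps of the first kind.

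\begin{lemma}\label{lem:flatten}
Let $\mathcal W$ be a finite set of linear isometric embeddings $\R^3\to\R^4$. There are an isometric identification $\VV=\R^3\oplus\R^4$, for which the coordinate axes of $\R^3$ are rational, and a neighborhood $\mathcal O$ of $\mathcal W$ in the space of such embeddings, with the following property. Let $\varphi:\R^3\to\R^4$ be continuous and piecewise affine, with finitely many linear parts, all in $\mathcal O$. Then the graph of $\varphi$ projects homeomorphically to $U$, and it is the graph of a map $U\to\hat U$ whose linear parts are restrictions of elements $g\in H$ with $\|g-1\|<\eta/3$.
\end{lemma}

\begin{proof}
The manifold of isometric embeddings is connected. So a generic one, $B$, is such that $A+B$ is injective for all $A\in\mathcal W$. The graphs $W_\pm$ of $\pm B$ are totally isotropic and dual to each other. The component of $(a,b)$ in $W_+$ is $(a_+,Ba_+)$, where $a_+=\frac12(a+B^Tb)$. For $b=Aa$ with $A\in\mathcal W$ and $a\neq0$,
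\begin{equation}\label{eq:mono}
\langle a_+,a\rangle=\tfrac14|Aa+Ba|^2>0 .
\end{equation}
Let $E_s$ be the isometry acting by $\exp(\pm s)$ on $W_\pm$ and trivially on $(W_+\oplus W_-)^\perp$. By \eqref{eq:mono}, the image under $E_s$ of the graph of $A$ tends to $W_+$ as $s\to+\infty$.

Identify $U$ isometrically with $\R^3$, and choose an isometry $I:\R^3\oplus\R^4\to\VV$ sending $(a,Ba)$ to the diagonal vector $(a,a)$. Use the identification $IE_s$, with $s$ large. The graph of each $A\in\mathcal W$ is then close to the diagonal, so it is the graph of $g|_U$ for some $g\in H$ with $\|g-1\|<\eta/3$. The $U$-coordinate of $IE_s(a,b)$, divided by $\exp(s)$, tends to $a_+$. So the map sending $a$ to the $U$-coordinate of $(a,Aa)$ has positive definite symmetric part.

These two properties are open in $A$ and in the identification. This gives $\mathcal O$, and it allows us to make the three axes rational. For $\varphi$ as in the statement, the $U$-coordinate $h(a)$ of $(a,\varphi(a))$ satisfies $\langle h(a)-h(a'),a-a'\rangle\geq c|a-a'|^2$ for some $c>0$. Thus $h$ is injective and proper, hence a homeomorphism.
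\end{proof}

\subsection{Proof of Theorem \ref{thm:family}}\label{sec:family}

\subsubsection*{Step 1: a finely folded sphere}
Take a finite, very dense set of \emph{sites} in $\mathbb S^2\subset\R^3$, no four on a circle, and consider its Voronoi decomposition. Let $[v,v']$ be the Voronoi edge between the sites $s$ and $s'$. Mark the point $m\in[v,v']$ on the bisector of the angle $\angle vsv'$. By symmetry, $s'$ gives the same point. The triangles $(s,v,m)$ triangulate $\mathbb S^2$. The \emph{predecessors} of a Voronoi vertex $v$ are its three sites, those of $m$ are $s,s',v,v'$, and a site has none. Every edge of the triangulation joins a vertex to one of its predecessors.

For $a$ in the triangle $(s,v,m)$, put $r(a)=d(s,a)$ and $\alpha(a)=\angle vsa$, and set
$$\varphi(a)=(\cos r,\ \sin r\cos\alpha,\ \sin r\sin\alpha,\ 0).$$
This map is continuous, and isometric on each triangle. Extend it homogeneously to a piecewise linear map $\R^3\to\R^4$. Let $\mathcal W$ consist of its linear parts, precomposed with all sign changes of the coordinates. Apply Lemma \ref{lem:flatten} to $\mathcal W$, and let $h:\R^3\to U$ be the homeomorphism given by the graph of $\varphi$. For each vertex $p$ of the triangulation, put $\hat p=(p,\varphi(p))\in\VV$. These vectors are isotropic, and they are orthogonal along edges.

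The predecessors of any vertex span a non-degenerate subspace of $\VV$, of which they give a basis. Indeed $\beta(\hat s,\hat s')=\cos d(s,s')-1\neq0$ for distinct sites, so the Gram determinant of three sites is non-zero. Moreover
$$\beta(\hat v,\hat v')=\cos d(v,v')-\cos(r(v)-r(v'))\neq0$$
since the triangle $(s,v,v')$ is non-degenerate. So the predecessors of $m$ span an orthogonal sum of two hyperbolic planes. We deduce the following extension property.

\begin{itemize}
\item[$(*)$] Replace the vectors of the predecessors of $p$ by sufficiently close rational isotropic vectors, still orthogonal along edges. Then there is a rational isotropic vector orthogonal to all of them and as close to $\hat p$ as we wish.
\end{itemize}

To see this, note that the orthogonal complement of the new vectors is rational, non-degenerate and close to the old one. So it contains real isotropic vectors close to $\hat p$. It is isotropic over $k$: by Witt cancellation, it has Witt index $1$ if $p=m$, and it is a hyperplane in a space of Witt index $2$ if $p=v$. Rational points are therefore dense in its isotropic cone.

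Let $\Delta\subset\R^3$ be a regular tetrahedron centered at $0$, with vertices colored $0,1,2,3$, and let $\Delta_i$ be the facet opposite to the color $i$. Give each site the color of a nearest vertex of $\Delta$. Let $S(p)$ consist of this color if $p$ is a site, and be the union of the sets $S(p')$ over the predecessors $p'$ otherwise. We take the sites so dense that:

\begin{itemize}
\item[$(**)$] if a triangle meets the cone over $\Delta_i$, then $i\notin S(p)$ for each of its vertices $p$.
\end{itemize}

\subsubsection*{Step 2: cones indexed by the tetrahedra of $\SO(3)$}
The group $K=\SO(U)\subset H$ acts isometrically on $\VV$ through the factor $\hat U$. Take the barycentric subdivision of a very fine smooth triangulation of $K$. Its vertices are colored $0,1,2,3$, and each tetrahedron $\sigma$ has one vertex of each color. Identify $\sigma$ with $\Delta$ by matching colors. Put $\operatorname{sgn}\sigma=\pm1$ according to whether this identification preserves orientation. Adjacent tetrahedra have opposite signs.

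For each vertex $p$ of the sphere and each simplex $\tau$ of $K$ whose set of colors is $S(p)$, we choose a rational isotropic vector $\hat p(\tau)$ close to $n\hat p$, for $n\in\tau$. We require it to be orthogonal to $\hat p'(\tau')$ for each predecessor $p'$, where $\tau'$ is the face of $\tau$ with colors $S(p')$. This is done by applying $(*)$, translated by $n$, first to the sites, then to the Voronoi vertices, then to the points $m$. (The existence of a nearby real vector is invariant under $K$, and the density argument applies to any rational predecessors.) The errors can be made uniformly small by taking the mesh small.

Fix a tetrahedron $\sigma$. Its faces provide a vector for each $p$. These vectors span totally isotropic simplicial cones over the triangles of the sphere; let $\mathcal G_\sigma\subset\VV$ be their union. Choose a rational $n_\sigma\in K$ in $\sigma$. Then $n_\sigma^{-1}\mathcal G_\sigma$ is a small rational perturbation of the graph of $\varphi$. So it is the graph of a piecewise linear map $\varphi_\sigma$ with linear parts close to those of $\varphi$. By Lemma \ref{lem:flatten}, $\mathcal G_\sigma$ is the graph of an $\eta$-small cone $g^\sigma$ with $\|n_\sigma^{-1}g^\sigma-1\|<\eta/3$.

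The group $K$ does not change $U$-coordinates. So by $(**)$, on a conical neighborhood of $h(\Delta_i)$, the function $g^\sigma$ depends only on the face of $\sigma$ opposite to the color $i$. Pair each tetrahedron with its neighbor across that face. Since every ray meets some $h(\Delta_i)$, we get
\begin{equation}\label{eq:signed}
\sum_{\sigma\,:\,g^\sigma_u\in c}\operatorname{sgn}\sigma=0\qquad\text{for all $u\neq0$ and all classes $c$.}
\end{equation}

\subsubsection*{Step 3: the sum of the Wess--Zumino numbers}
For large $t$, the ball $t\,h(\Delta)$ contains the supports of all the forms $(\bar g^\sigma)^*\Theta$. Also, the restriction of $\bar g^\sigma$ to $t\,h(\Delta_i)$ depends only on the face of $\sigma$ opposite to $i$. So the maps
$$\sigma=\Delta\longrightarrow\GL(\hat U),\qquad a\longmapsto\bar g^\sigma(t\,h(a))$$
glue to a continuous, piecewise smooth map $\Psi:K\to\GL(\hat U)$. As the mesh is small, $\|n^{-1}\Psi(n)-1\|<1$ for all $n\in K$. Hence $\Psi$ is linearly homotopic to the inclusion. The restriction of $\Theta$ to $K$ is a volume form, so
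\begin{equation}\label{eq:period}
\sum_\sigma\operatorname{sgn}\sigma\cdot\wz(g^\sigma)=\pm\int_K\Psi^*\Theta=\pm\int_K\Theta\neq0 .
\end{equation}

\subsubsection*{Step 4: removing the signs}
Choose $l_j>0$ such that the point with coordinate $l_j$ on the $j$-th axis of $\R^3$ is rational. Let $\psi$ be the periodic folding of $\R^3$ onto the box $\prod_j[-l_j,l_j]$ given by the reflections in its faces. The map $\varphi_\sigma\circ\psi$ is periodic, its graph is made of rational polyhedra, and its linear parts lie in $\mathcal O$ by the choice of $\mathcal W$. By Lemma \ref{lem:flatten}, it defines an origami as in Lemma \ref{lem:periodic}, whose germ at $0$ is equivalent to $g^\sigma$. So $g^\sigma$ belongs to a balanced family $\mathcal F_\sigma$ of $\eta$-small cones with total number zero.

Take the cone $g^\sigma$ for each positive $\sigma$, and the family $\mathcal F_\sigma$ with one copy of $g^\sigma$ removed for each negative $\sigma$. The resulting family is balanced by \eqref{eq:signed}, and its total number is the sum \eqref{eq:period}. \qed

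\section{Totally geodesic complexes in arithmetic manifolds}\label{sec:complex}

From now on, $k$ is totally real and $q$ is an anisotropic quadratic form on $k^{d+1}$, $d\geq 3$, of signature $(d,1)$ and definite at the other places. The uniform arithmetic lattices \emph{of simplest type} are those commensurable to some $\SO(q,\mathcal O_k)$. Let $\G\subset\SO(q,\mathcal O_k)\cap\SO_0(d,1)$ be torsion-free of finite index, and let $M=\G\backslash\HH^d$. We use two results from the theory of special cube complexes.

\begin{theorem}[Bergeron--Haglund--Wise \cite{BHW}, Haglund--Wise \cite{HW}]\label{thm:bhw}
Every convex cocompact subgroup of $\G$ is virtually compact special, is separable in $\G$, and is a retract of a subgroup of finite index of $\G$.
\end{theorem}

\begin{theorem}[Wise \cite{Wise}; see Theorem 1.4 of \cite{She}]\label{thm:wise}
Let $\Sigma$ be a malnormal quasiconvex subgroup of a virtually compact special hyperbolic group $\Lambda$. There is a subgroup $\dot\Sigma$ of finite index in $\Sigma$ with the following property. Every normal subgroup of finite index of $\Sigma$ contained in $\dot\Sigma$ is the intersection of $\Sigma$ with a normal subgroup of finite index of $\Lambda$.
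\end{theorem}

Choose a rational positive definite subspace $U\subset\R^{d,1}$ of dimension $3$, and let $\pi:\HH^d\to U$ be the restriction of the orthogonal projection. We view $H$ as a subgroup of $\SO_0(V)$. For a rational subspace $W\subset U$, the set $\wt Y_W=\pi^{-1}(W)$ is totally geodesic of codimension $3-\dim W$. The subgroup $\G_W\subset\G$ fixing $W^\perp\cap U$ pointwise acts cocompactly on it, because $q$ is anisotropic. For $W=0$ we write $\wt Z$ and $\G_Z$.

Fix a balanced family $(g^i)_{i\in I}$ of $\eta$-small cones with $\sum\wz(g^i)\neq0$. The \emph{jump} of a piecewise constant function $G$ across a cooriented hypersurface is $(G^-)^{-1}G^+$.

\begin{definition}\label{def:pleat}
A \emph{pleating} of a finite cover $M'=\G'\backslash\HH^d$ is a compact piecewise totally geodesic complex $X\subset M'$ of dimension $d-1$, with the following data and properties.
\begin{enumerate}
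\item The $(d-1)$-faces of the preimage of $X$ in $\HH^d$ are cooriented and carry elements of $\SO_0(V)$, equivariantly for the action of $\G'$ by conjugation.
\item On every ball of radius $2$, these elements are the jumps of a function $z\mapsto\g\,g(\pi(\g^{-1}z))\,\g^{-1}$, where $\g\in\SO_0(d,1)$ and $g$ is an $\eta$-small cone.
\item There are finitely many disjoint closed totally geodesic submanifolds $Z_a\subset X$ of codimension $3$, called \emph{vertices}, whose normal bundles are trivialized by $U$. Along $Z_a$ the jumps are given, in this trivialization, by a cone $g^{i(a)}$. Near any other point they are given by a cone of rank at most $2$.
\end{enumerate}
The trivializations orient the vertices, and we put $\zeta(X)=\sum_a\wz(g^{i(a)})[Z_a]\in H_{d-3}(X;\R)$.
\end{definition}

\begin{proposition}\label{prop:real}
Some finite cover $M'$ of $M$ has a connected pleating $X$ such that $\zeta(X)$ is non-zero in $H_{d-3}(M';\R)$, and $\pi_1X$ injects in $\G$ as a convex cocompact subgroup with non-empty domain of discontinuity.
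\end{proposition}

\subsection{An embedding lemma}

Choose a finite set $\mathcal P$ of rational planes of $U$ off which all the $g^i$ are locally constant. Choose a finite set $\mathcal L$ of rational lines in these planes, containing their pairwise intersections. We add lines so that each plane contains a positive even number of them. The lines cut the planes into convex \emph{sectors}. A \emph{model} is a set $\mathcal M=\pi^{-1}(C)$, with its length metric, where $C$ is a union of closed sectors and of closed half-lines of $\mathcal L$. There are finitely many models.

For a convex polyhedral cone $C_1\subset U$ we have
\begin{equation}\label{eq:dist}
\sinh d(z,\pi^{-1}(C_1))=\operatorname{dist}(\pi(z),C_1).
\end{equation}
For two such cones and $x\in C_1$, the distance from $x$ to $C_1\cap C_2$ is at most a constant times its distance to $C_2$. By \eqref{eq:dist} and the concavity of $\operatorname{arsinh}$, the same holds for their preimages, which are convex. So there is $L$ such that the inclusion of every model in $\HH^d$ is $L$-bi-Lipschitz.

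Let $X$ be a compact connected complex with a length metric. A map $j:X\to M$ is \emph{$R$-modelled} if, for each $x\in X$, there are a model $\mathcal M$, a simply connected open set $T\subset\mathcal M$ containing the $R$-ball about a point $m$, and a local isometry $\iota:(T,m)\to(X,x)$ such that $j\circ\iota$ is the restriction of a Riemannian covering $\HH^d\to M$. Local isometries are understood to be local homeomorphisms. This property passes to finite covers of $X$.

\begin{lemma}\label{lem:embed}
There are $R_0$ and $L'\geq L$, depending only on $L$, such that the following holds if $j$ is $R$-modelled with $R\geq R_0$. The lift $\wt X\to\HH^d$ is an $L'$-bi-Lipschitz embedding. The group $\pi_1X$ injects in $\G$ with convex cocompact image. For any $D$, the map $j$ lifts to an embedding in a finite cover of $M$, such that the components of the preimage of $X$ in $\HH^d$ are more than $D$ apart.
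\end{lemma}

\begin{proof}
Lift $\iota$ to $T\to\wt X$. A geodesic of $\wt X$ of length less than $R$ starting at $\iota(m)$ lifts to a path in $T$. This path is a geodesic of $\mathcal M$, since a shorter one would stay in $T$ and project to a shorter path in $\wt X$. So geodesics of $\wt X$ map to paths of $\HH^d$ which are $L$-bi-Lipschitz at scales less than $R$. For $R$ large, the local-to-global principle (Chapter 3 of \cite{CDP}) shows that they are quasigeodesics with constants depending only on $L$. These two facts give the bi-Lipschitz bound, and hence the assertion on $\Lambda=\pi_1X$.

By cocompactness, the elements $\g\in\G$ with $d(\g\wt X,\wt X)\leq D$ form finitely many double cosets of $\Lambda$. By separability, some subgroup of finite index contains $\Lambda$ and avoids the non-trivial ones. It defines the required cover.
\end{proof}

\subsection{Proof of Proposition \ref{prop:real}}

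We choose constants $R\ll R_1\ll D\ll D_1$, each large in terms of the previous ones and of $\mathcal P,\mathcal L$.

\subsubsection*{Step 1: the strata of codimension three and two}
By Theorem \ref{thm:bhw}, we may replace $\G$ by a subgroup of finite index which retracts onto $\G_Z$, and such that $d(\g\wt Z,\wt Z)>D_1$ for $\g\in\G\smallsetminus\G_Z$. Then $Z=\G_Z\backslash\wt Z$ is embedded in $M$, and
\begin{equation}\label{eq:Z}
[Z]\neq0\quad\text{in }H_{d-3}(M;\R).
\end{equation}
For $\ell\in\mathcal L$, the manifold $Z$ is a two-sided hypersurface of $Y_\ell=\G_\ell\backslash\wt Y_\ell$. By \eqref{eq:Z}, it is non-separating. Let $X^1$ be the union of the $Y_\ell$, glued abstractly along $Z$. For $P\in\mathcal P$, let $X^1_P$ be the union of those with $\ell\subset P$. The map $X^1_P\to M$ is $R$-modelled: use the $2R$-neighborhood of $\wt Z$ for points within $R$ of $Z$, and a ball in $\wt Y_\ell$ otherwise.

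\subsubsection*{Step 2: the strata of codimension one}
Apply Lemma \ref{lem:embed} to $X^1_P$, and intersect the resulting subgroup with $\G_P$. This embeds $X^1_P$ in a finite cover $Y_P$ of $\G_P\backslash\wt Y_P$. In $\wt Y_P$, call \emph{walls} the lifts of the $Y_\ell\subset Y_P$, and \emph{corners} the lifts of $Z\subset Y_P$. The universal cover of $X^1_P$ is a tree of walls, in which distinct corners are more than $D_1$ apart. So the lemma gives:

\begin{itemize}
\item[$(\dagger)$] Two distinct walls at distance at most $D$ share a corner. The walls at distance at most $D$ from a corner contain it, and there is one of them for each $\ell\subset P$.
\end{itemize}

Let $X^2$ be obtained by gluing each $Y_P$ to $X^1$ along $X^1_P$. Then $X^2\to M$ is $R$-modelled, with charts of three kinds.
\begin{itemize}
\item If $x$ is within $R_1$ of $Z$, use the $2R_1$-neighborhood of $\wt Z$ in $\bigcup_P\wt Y_P$. It maps to $X^2$ by a local isometry, by $(\dagger)$.
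\item If not, but $x$ is within $R$ of a point $y\in Y_\ell$, use the $2R$-ball about a lift of $y$ in $\bigcup_{P\supset\ell}\wt Y_P$. No other wall meets this ball. Indeed, by $(\dagger)$ and \eqref{eq:dist}, the distance from $y$ to $Z$ would otherwise be bounded in terms of $R$ and $\mathcal L$.
\item In the remaining case, use an $R$-ball in $\wt Y_P$.
\end{itemize}

Let $Q_P$ be the manifold with corners obtained by cutting $Y_P$ along $X^1_P$. Its boundary is connected. Indeed, number the $2m$ sectors of $P$ cyclically. Leave $Z$ along $Y_\ell$ in the direction $u\in\ell$, staying on one side of $Y_\ell$. We come back to $Z$ from the direction $-u$, on the same side. So $\partial Q_P$ joins the sector $j$ to the sector $j+m-1$, and $m-1$ is prime to $2m$ because $m$ is even. It follows that $Q_P$ is connected as well.

The universal cover $\wt Q_P$ is a convex polyhedron bounded by walls, so $\pi_1Q_P$ is convex cocompact. As in Step 1, $\partial Q_P\to M$ is $R$-modelled, the models being preimages of boundaries of sectors. So $\Sigma_P=\pi_1\partial Q_P$ injects in $\G$ and is convex cocompact.

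We claim that $\Sigma_P$ is malnormal in $\pi_1Q_P$. If a non-trivial element preserves two components of $\partial\wt Q_P$, then its axis is at a distance from both which is bounded in terms of $L'$. So they contain points at a distance bounded in terms of $L'$. If these points lie on the same wall, they are in the same component by convexity. Otherwise, by $(\dagger)$, both are close to a corner. Near this corner $\wt Q_P$ coincides with the preimage of a sector, whose boundary is connected. This proves the claim. Let $\dot\Sigma_P\subset\Sigma_P$ be given by Theorem \ref{thm:wise}.

\subsubsection*{Step 3: a labelled cover}
For each $\ell=\R u$ in $\mathcal L$, the balancing condition gives a permutation $\sigma_\ell$ of $I$ such that $g^i_u$ is equivalent to $g^{\sigma_\ell(i)}_{-u}$. Replace $I$ by an orbit of the group they generate on which the sum of the $\wz(g^i)$ is non-zero. Build a connected cover $X^1_I$ of $X^1$ as follows. Start from $Z\times I$. For all $i$ and $\ell$, attach a copy of $Y_\ell$ cut along $Z$, leaving $Z\times\{i\}$ in the direction $u$ and $Z\times\{\sigma_\ell(i)\}$ in the direction $-u$.

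An \emph{elevation} of $\partial Q_P$ to a cover of $X^1$ is a component of the pull-back of that cover under $\partial Q_P\to X^1$. An elevation to $X^1_I$ passes through a sequence of pairs ($i$, sector of $P$). By the choice of the $\sigma_\ell$, the label of $g^i$ on that sector is the same for all these pairs. So each elevation has a well-defined label. The same then holds in any further cover.

Since $\dot\Sigma_P$ is separable in $\G$, it is the intersection of $\Sigma_P$ with a subgroup of finite index of $\G$. So there is a finite connected regular cover $\hat X^1\to X^1$, factoring through $X^1_I$, such that for each $P$ the preimage $\hat\Sigma_P$ of $\pi_1\hat X^1$ in $\Sigma_P$ lies in $\dot\Sigma_P$. Every elevation of $\partial Q_P$ to $\hat X^1$ is the regular cover with group $\hat\Sigma_P$. By Theorem \ref{thm:wise}, $Q_P$ has a finite regular cover $\hat Q_P$ in which every boundary component is this same cover of $\partial Q_P$. Let $n_P$ be the number of these components.

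Take $N$ copies of $\hat X^1$, where $N$ is a common multiple of the $n_P$. For each $P$ and each elevation of $\partial Q_P$ to $\hat X^1$, attach $N/n_P$ copies of $\hat Q_P$ along the $N$ copies of that elevation, and give them its label. We obtain a finite cover of $X^2$. Let $X$ be one of its components.

Each $(d-1)$-face of $X$ now has a label. Each component $Z_a$ of the preimage of $Z$ has an index $i(a)\in I$, and the labels around $Z_a$ are those of $g^{i(a)}$. Since $X$ contains a positive number of whole copies of $\hat X^1$, the image of $\sum_a\wz(g^{i(a)})[Z_a]$ in $H_{d-3}(M;\R)$ is a positive multiple of $\sum_{i\in I}\wz(g^i)\,[Z]$. It is non-zero by \eqref{eq:Z}.

\subsubsection*{Step 4: embedding}
By Lemma \ref{lem:embed}, $X$ embeds in a finite cover $M'$, with the components of its preimage $\mathcal X\subset\HH^d$ more than $D$ apart. A face of $\mathcal X$ over $Y_P$ lies in $\g\wt Y_P$, where $\g\in\G$ is determined modulo $\G_P$ by the map to $Y_P$. Its label $\lambda$ acts only on the plane spanned by $e$ and $P^\perp\cap U$, which $\G_P$ fixes pointwise. So the coorientation and the element $\g\lambda\g^{-1}$ are well defined, and we attach them to the face. Properties (1) and (3) of Definition \ref{def:pleat} hold by construction.

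A ball of radius $2$ meets $\mathcal X$ in a set of intrinsic diameter at most $4L'<R$, and the same is true for a model. So in this ball $\mathcal X$ coincides with one of the three kinds of charts in Step 2. In such a chart the labels are those of some $g^i$ or of one of its germs. This gives (2).

For the same reason, $\wt X$ coincides with a model in the ball of radius $R/2L'$ about a point of a vertex. As $R$ is large, some point of this ball is farther from $\wt X$ than the quasiconvexity constant of $\wt X$, which depends only on $L'$. So the limit set of $\pi_1X$ is not the whole sphere. \qed

\section{Proof of Theorem \ref{thm:C}}\label{sec:bend}

In this section, the constants in $O(\cdot)$ depend only on $d$ and $\kappa$. In particular they do not depend on the cones. For $z\in\HH^d$, let $\|\cdot\|_z$ be the operator norm for the Euclidean structure $|\xi+sz+te|^2=|\xi|^2+s^2+t^2$ on $V$.

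\begin{lemma}\label{lem:estimate}
Let $g$ be an $\eta$-small cone, and let $z,z'\in\HH^d$ be generic points with $d(z,z')\leq2$. Then $\lambda=g(\pi(z))^{-1}g(\pi(z'))$ satisfies $\|\lambda-1\|_z=O(\eta)$.
\end{lemma}

\begin{proof}
Let $z_0$ be the projection of $z$ to $\wt Z$, and let $r=|\pi(z)|=\sinh d(z,z_0)$. We have $\|\lambda-1\|_{z_0}\leq\eta$, so we may assume that $r$ is large. The unit vectors $x,x'$ in the directions of $\pi(z),\pi(z')$ then satisfy $|x-x'|=O(1/r)$. The map $y\mapsto g(x)^{-1}g(y)y-y$ is continuous and piecewise linear, hence $\eta$-Lipschitz, and it vanishes at $x$. So $(\lambda-1)x'=O(\eta/r)$, and therefore $(\lambda-1)x=O(\eta/r)$. Since $\lambda$ is an isometry, we also get $\langle(\lambda-1)y,x\rangle=O(\eta/r)$ for unit vectors $y\in\hat U$, and
$$\langle(\lambda-1)x,x\rangle=-\tfrac12\langle(\lambda-1)x,(\lambda-1)x\rangle=O(\eta/r^2).$$
The transvection from $z_0$ to $z$ has norm $O(r)$ on the plane spanned by $z_0$ and $x$, and it is trivial on the orthogonal complement. As $\lambda$ fixes $z_0$, the conjugate of $\lambda-1$ by this transvection is $O(\eta)$.
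\end{proof}

\begin{proposition}\label{prop:bend}
Let $\eta$ be small enough, in terms of $d$ and $\kappa$ only, and let $X$ be a pleating of $M'=\G'\backslash\HH^d$. There are a representation $\rho:\G'\to\SO_0(V)$ and a $\rho$-equivariant spacelike immersion $F:\HH^d\to\mathcal Q$, with principal curvatures $O(\eta)$, such that $\cs(F)$ is Poincar\'e dual to the image of $\zeta(X)$.
\end{proposition}

\begin{proof}
A piecewise constant function with the prescribed jumps exists locally, and it is unique up to left multiplication. Since $\HH^d$ is simply connected, there is a global one, $G:\HH^d\to\SO_0(V)$. For $\g\in\G'$, the function $z\mapsto G(\g z)\g$ has the same jumps. So $G$ satisfies \eqref{eq:equiv} for a unique homomorphism $\rho$.

Write $\kappa$ as a function of the radius. For $0<\delta\leq1$, set
$$G_\delta(z)=c_\delta\int G(z')\,\kappa\Big(\frac{d(z,z')}\delta\Big)dz',\qquad \bar F(z)=\int G(z')z'\,\kappa(d(z,z'))\,dz',$$
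where $c_\delta$ normalizes the mass of the kernel to $1$. The map $G_\delta$ satisfies \eqref{eq:equiv}, and $\bar F$ is $\rho$-equivariant.

Let $z_0$ be a generic point. By Definition \ref{def:pleat}(2) and Lemma \ref{lem:estimate}, we have $\|G(z_0)^{-1}G-1\|_{z_0}=O(\eta)$ on the ball of radius $2$ about $z_0$. So on the ball of radius $1$, the map $G(z_0)^{-1}G_\delta$ is $O(\eta)$-close to $1$. On the same ball, $G(z_0)^{-1}\bar F$ is $O(\eta)$-close in the $C^2$ norm to a fixed positive multiple of the inclusion. Hence the radial projection $F$ of $\bar F$ to $\mathcal Q$ is a spacelike immersion with principal curvatures $O(\eta)$. For the appropriate unit normal, $G(z_0)^{-1}\Phi_F$ is $O(\eta)$-close to $1$ as well. So the $G_\delta$ are framings linearly homotopic to $\Phi_F$, and $\cs(F)=[G_\delta]$ for every $\delta$.

We compute this class for small $\delta$. If a cone $g$ is invariant along a line $\ell$, then $g\circ\pi$ and its convolution are invariant under the subgroup of $\SO_0(d,1)$ fixing $\ell^\perp\cap U$ pointwise. The orbits of this subgroup have codimension $2$, so the pull-back of $\Theta$ vanishes. Thus $G_\delta^*\Theta$ is supported in disjoint tubular neighborhoods of the vertices.

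By the same symmetry argument, near $Z_a$ the map $G_\delta$ factors through $\pi$. So $G_\delta^*\Theta$ is there the pull-back of a $3$-form $\omega_{a,\delta}$ on $U$, supported in a ball of radius at most a constant times $\delta$. It is therefore $\int_U\omega_{a,\delta}$ times the Thom class of $Z_a$ in cohomology. In exponential coordinates $\xi$ at a point of $\wt Z$, the function $g^{i(a)}\circ\pi$ is $g^{i(a)}$ evaluated on the $U$-component of $\xi$. After rescaling by $1/\delta$, the hyperbolic kernel converges smoothly to the Euclidean one. Hence $\int_U\omega_{a,\delta}\to\wz(g^{i(a)})$ as $\delta\to0$, and the formula follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
After passing to a finite cover, we are in the setting of Section \ref{sec:complex}. Choose $\eta$ so that Proposition \ref{prop:bend} applies and gives principal curvatures in $(-\mu,\mu)$. Take a family as in Theorem \ref{thm:family} and a pleating $X\subset M'=\G'\backslash\HH^d$ as in Proposition \ref{prop:real}. Put $\Lambda=\pi_1X$.

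Choose $t\in\G'$ with both fixed points in a small ball of the domain of discontinuity of $\Lambda$. After replacing $t$ by a large power, Klein's combination theorem shows that $\Lambda$ and $t$ generate a convex cocompact free product $\Lambda*\langle t\rangle$. By Theorem \ref{thm:bhw}, a subgroup $\G_1$ of finite index of $\G'$ retracts onto it. Compose the retraction with the projection to $\langle t\rangle=\Z$. Let $\G_n$ be the preimage of $n\Z$, and let $M_n=\G_n\backslash\HH^d$.

The pleating $X$ lifts to $M_1$, and this lift has $n$ disjoint lifts $X_1,\dots,X_n$ in $M_n$. The retraction restricts to a retraction
$$\G_n\longrightarrow t\Lambda t^{-1}*\dots*t^n\Lambda t^{-n}*\langle t^n\rangle,$$
in which the first $n$ factors are the fundamental groups of the $X_j$. The image of $\zeta(X)$ in $H_{d-3}(\Lambda;\R)$ is non-zero, since its image in $H_{d-3}(\G';\R)$ is. As $d-3\geq1$, the homology of a free product in this degree is the direct sum of the homologies of the factors. So the classes $\zeta(X_j)$ are linearly independent in $H_{d-3}(M_n;\R)$. Let $\alpha_j$ be their Poincar\'e duals.

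For any $J$, the union of the $X_j$ with $j\in J$ is a pleating of $M_n$, because distinct lifts of $X$ to $\HH^d$ are far apart. Proposition \ref{prop:bend} gives $\rho_J$ and $F_J$. For $J=\varnothing$ we take $G=1$.
\end{proof}

\section{Proof of Theorems \ref{thm:A} and \ref{thm:B}}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Apply Theorem \ref{thm:C} with $\eps=-1$. The $2^n$ classes $\cs(F_J)$ are distinct, and they remain distinct in every finite cover of $M_n$. Proposition \ref{prop:ads} gives the first assertion and the lower bound.

For the upper bound, lift a triangulation of $M_1$ to $M_n$. It gives a presentation of $\G_n$ with $O(n)$ generators and with relations of length at most $3$. So $\mathrm{Hom}(\G_n,\PO_{d,2}(\R))$ is a union of components of a real algebraic set defined by equations of bounded degree in $O(n)$ variables. By Milnor's bound \cite{Mil}, it has at most $C^n$ components. The same then holds for $\chi(\G_n,\PO_{d,2}(\R))$, and for its union of components $\chi^{\mathrm s}(\G_n,\PO_{d,2}(\R))$.
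\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Apply Theorem \ref{thm:C} with $\eps=1$ and $\mu<1$, and then Proposition \ref{prop:hyp}.
\end{proof}

\begin{thebibliography}{GGKW17}

\bibitem[Apa91]{Apa} B. Apanasov, \emph{Non-standard uniformized conformal structures on hyperbolic manifolds}, Invent. Math. 105 (1991).

\bibitem[BC08]{BC} M. Baker and D. Cooper, \emph{A combination theorem for convex hyperbolic manifolds, with applications to surfaces in 3-manifolds}, J. Topol. 1 (2008).

\bibitem[Bar08]{Bar08} T. Barbot, \emph{Causal properties of AdS-isometry groups I: causal actions and limit sets}, Adv. Theor. Math. Phys. 12 (2008).

\bibitem[Bar15]{Bar15} T. Barbot, \emph{Deformations of Fuchsian AdS representations are quasi-Fuchsian}, J. Differential Geom. 101 (2015).

\bibitem[BBD+12]{survey} T. Barbot, F. Bonsante, J. Danciger, W. Goldman, F. Gu\'eritaud, F. Kassel, K. Krasnov, J.-M. Schlenker and A. Zeghib, \emph{Some open questions on anti-de Sitter geometry}, arXiv:1205.6103.

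\bibitem[BM12]{BM} T. Barbot and Q. M\'erigot, \emph{Anosov AdS representations are quasi-Fuchsian}, Groups Geom. Dyn. 6 (2012).

\bibitem[BS06]{BS} A. Bart and K. Scannell, \emph{The generalized cuspidal cohomology problem}, Canad. J. Math. 58 (2006).

\bibitem[BHW11]{BHW} N. Bergeron, F. Haglund and D. Wise, \emph{Hyperplane sections in arithmetic hyperbolic manifolds}, J. Lond. Math. Soc. 83 (2011).

\bibitem[CS74]{CS} S.-S. Chern and J. Simons, \emph{Characteristic forms and geometric invariants}, Ann. of Math. 99 (1974).

\bibitem[CDP90]{CDP} M. Coornaert, T. Delzant and A. Papadopoulos, \emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441, Springer, 1990.

\bibitem[ES22]{ES} C. El Emam and A. Seppi, \emph{On the Gauss map of equivariant immersions in hyperbolic space}, J. Topol. 15 (2022).

\bibitem[GGKW17]{GGKW} F. Gu\'eritaud, O. Guichard, F. Kassel and A. Wienhard, \emph{Anosov representations and proper actions}, Geom. Topol. 21 (2017).

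\bibitem[GW12]{GW} O. Guichard and A. Wienhard, \emph{Anosov representations: domains of discontinuity and applications}, Invent. Math. 190 (2012).

\bibitem[HW12]{HW} F. Haglund and D. Wise, \emph{A combination theorem for special cube complexes}, Ann. of Math. 176 (2012).

\bibitem[Ize00]{Ize} H. Izeki, \emph{Quasiconformal stability of Kleinian groups and an embedding of a space of flat conformal structures}, Conform. Geom. Dyn. 4 (2000).

\bibitem[JM87]{JM} D. Johnson and J. Millson, \emph{Deformation spaces associated to compact hyperbolic manifolds}, in Discrete groups in geometry and analysis, Progr. Math. 67, Birkh\"auser, 1987.

\bibitem[KM96]{KM} M. Kapovich and J. Millson, \emph{On the deformation theory of representations of fundamental groups of compact hyperbolic 3-manifolds}, Topology 35 (1996).

\bibitem[LM19]{LM} G.-S. Lee and L. Marquis, \emph{Anti-de Sitter strictly GHC-regular groups which are not lattices}, Trans. Amer. Math. Soc. 372 (2019).

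\bibitem[Mes07]{Mess} G. Mess, \emph{Lorentz spacetimes of constant curvature}, Geom. Dedicata 126 (2007).

\bibitem[Mil64]{Mil} J. Milnor, \emph{On the Betti numbers of real varieties}, Proc. Amer. Math. Soc. 15 (1964).

\bibitem[Mis74]{Mis} A. Mishchenko, \emph{Infinite-dimensional representations of discrete groups, and higher signatures}, Izv. Akad. Nauk SSSR Ser. Mat. 38 (1974).

\bibitem[MST23]{MST} D. Monclair, J.-M. Schlenker and N. Tholozan, \emph{Gromov--Thurston manifolds and anti-de Sitter geometry}, arXiv:2310.12003.

\bibitem[Mon26]{Mon} C. Monroe, \emph{Branched bending in finite-volume hyperbolic manifolds}, arXiv:2604.22004.

\bibitem[She21]{She} S. Shepherd, \emph{Imitator homomorphisms for special cube complexes}, arXiv:2107.10925.

\bibitem[Wis21]{Wise} D. Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Stud. 209, Princeton University Press, 2021.

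\bibitem[Zal58]{Zal} V. Zalgaller, \emph{Isometric imbedding of polyhedra}, Dokl. Akad. Nauk SSSR 123 (1958).

\end{thebibliography}

\end{document}
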